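\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\QED}{\hfill Q. E. D.\medskip}

\begin{document}

\title[Singularities of higher multiplicity]
{Singularities of higher multiplicity in almost calibrated
Lagrangian mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lagrangian surface, mean curvature flow, tangent flow,
multiplicity one problem.}

\begin{abstract}
We show that multiplicity one fails for the almost calibrated
Lagrangian mean curvature flow. For every $m\geq2$ we find an
embedded exact Lagrangian surface in $\C^2$, with arbitrarily small
Lagrangian angle, whose tangent flow at the first singular time is
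a single plane of multiplicity $m$. For $m=2$ we also give a closed
embedded example in a flat torus.
\end{abstract}

\maketitle

Mathematics Subject Classification (2020): 53E10 (primary), 53D12,
53C38 (secondary).

\section{Introduction}

We study the first singularity of a Lagrangian surface which moves
by mean curvature and is almost calibrated, that is, its Lagrangian
angle satisfies $\inf\cos\theta>0$. By the work of Chen-Li \cite{CL}
and Neves \cite{N1}, every tangent flow is a finite union of planes
with integer multiplicities. The multiplicity one problem asks
whether these integers must equal one (see the survey \cite{N2} for
background). It is the Lagrangian counterpart of Ilmanen's
conjecture for embedded surfaces in $\R^3$, which was proved by
Bamler-Kleiner \cite{BK}. Some hypothesis on the angle is needed:
the product of a line with a collapsing plane loop gives two
oppositely oriented sheets, and this is excluded by $\cos\theta>0$.

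The problem is basic to Joyce's program \cite{J}, since the finer
theory of singularities due to Lotay-Schulze-Sz\'ekelyhidi
\cite{LSS} and Li-Sz\'ekelyhidi \cite{LS} assumes multiplicity one.
Wood \cite{Wo} proved multiplicity one for $O(n)$-equivariant almost
calibrated flows. The singularities constructed by Lotay-Oliveira
\cite{LO}, Sz\'ekelyhidi \cite{Sz} and Stolarski-Su \cite{SS} are
neck pinches between two distinct cones of multiplicity one. As far
as we know, no almost calibrated singularity of higher multiplicity
has been found. The purpose of this paper is to show that every
multiplicity occurs.

\vspace{.15in}

\noindent{\bf Definition } {\it A singular point is called an
$m$-fold planar singularity if there is a plane $P$ such that every
tangent flow at the point is, at negative times, the static plane
$P$ with multiplicity $m$.}

\vspace{.15in}

Below, $(x,y)$ are complex coordinates for the rotated complex
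structure, in which holomorphic curves are special Lagrangian.

\vspace{.15in}

\noindent{\bf Main Theorem 1 } {\it Let $m\geq2$ and
$\varepsilon>0$. There is a properly embedded Lagrangian surface
$\Sigma_0\subset\C^2$, diffeomorphic to $\R^2$ and with
$\sup|\theta|<\varepsilon$, whose mean curvature flow $\Sigma_t$ has
a finite maximal time $T$ and the following properties.
\begin{enumerate}
\item The origin is the only singular point at time $T$, and it is
an $m$-fold planar singularity.
\item As $t\to T$, $1/\sup|A|$ is comparable to a function
$\lambda(t)=o(\sqrt{T-t})$, and along every sequence $t_j\to T$ a
subsequence of $\lambda(t_j)^{-1}\Sigma_{t_j}$ converges smoothly to
$\{x=\kappa y^m\}$ for some $\kappa$ with $|\kappa|=1$.
\end{enumerate}
Moreover $\Sigma_0$ is the image of a special Lagrangian surface of
quadratic area growth under a compactly supported Hamiltonian
isotopy.}

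\vspace{.15in}

The surface $\{x=y^2\}$ appears as a possible singularity model in
the work of Lambert-Lotay-Schulze \cite{LLS}; by (2) it does arise.
Higher multiplicity also occurs for closed surfaces.

\vspace{.15in}

\noindent{\bf Main Theorem 2 } {\it For every $\varepsilon>0$ there
are a flat Calabi-Yau torus of complex dimension two and a closed
embedded Lagrangian surface of genus two in it, Hamiltonian isotopic
to a special Lagrangian and with $\sup|\theta|<\varepsilon$, whose
mean curvature flow becomes singular in finite time. Every singular
point at that time is a $2$-fold planar singularity.}

\vspace{.15in}

\noindent{\bf Remark } {\it Products with flat factors give examples
in every dimension $n\geq2$. In the rotated complex structure our
flows are symplectic mean curvature flows with K\"ahler angle
$|\theta|$, so multiplicity one fails for these as well.
Embeddedness need not be preserved in codimension two, and we assert
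it only at time zero. The examples have a finite symmetry group, and
we make no claim about generic initial data.}

\vspace{.15in}

One of our estimates uses an idea of Han-Li \cite{HL}. They applied the
maximum principle to $|H|^2$ divided by a power of the cosine of a
multiple of $\theta$, and found that a translating soliton with small
angle is slow compared with its curvature. We apply such a quotient,
with a weight, to the flow itself. It allows us to show that a
symmetric flow which starts near an $m$-fold branched plane looks,
at every small scale and as long as it exists, like a curve
$z\mapsto(az^m,bz)$. The size and phase of this curve are recorded by
a complex period $E$, which cannot vanish while the flow is smooth.
As in the blow-up example of \cite{HL}, the singularity is then
detected by a weighted area: Stokes' formula compares $E$ with a
solution of the linear heat equation, and in a one-parameter family
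of flows a winding number forces $E$ to vanish.

Branched special Lagrangians close to a double cover were studied by
He \cite{He}. The use of the phase of a bubble to locate blow-up in
a one-parameter family has a precedent in the study of the harmonic
map and Landau-Lifshitz flows \cite{BW}.

\section{Preliminaries}

Let $z_k=x_k+iy_k$ be the standard coordinates of $\C^2$, with
K\"ahler form $\omega$ and $\Omega=dz_1\wedge dz_2$. Put
$x=x_1+ix_2$ and $y=y_1-iy_2$. Then
$$dx\wedge dy=\omega-i\operatorname{Im}\Omega,\qquad
\re\Omega=\tfrac i2(dx\wedge d\bar x+dy\wedge d\bar y).$$
From now on, holomorphic refers to $(x,y)$. On an oriented
Lagrangian surface $\Omega=e^{i\theta}d\mu$, so that
\begin{equation}\label{form}
dx\wedge dy=-i\sin\theta\,d\mu .
\end{equation}
The Lagrangians with $\theta=0$ are the holomorphic curves. For a
real function $u$, the graph $y=2\partial_xu$ is Lagrangian, and
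$\theta$ is the sum of the arctangents of the eigenvalues of $D^2u$.

We recall the standard facts that we need (see \cite{CY}, \cite{E},
\cite{Sm}). A complete immersion with $A$ and all $\nabla^kA$ bounded
has a unique mean curvature flow $\partial_tF=H$ with bounded
curvature on compact subintervals of a maximal interval $[0,T)$. If
$T<\infty$, then $|A|$ is unbounded. The flow depends continuously on
the initial immersion and preserves its symmetries. A bound
$|A|\leq C/\rho$ on a backward parabolic neighborhood of size $\rho$
gives $|\nabla^kA|\leq C(k)\rho^{-k-1}$ at its center. This remains
true for neighborhoods truncated at $t=0$, if the initial surface
satisfies such bounds. The Lagrangian condition is preserved,
$H=J\nabla\theta$, and with $\Box=\partial_t-\Delta$,
\begin{equation}\label{evol}
\Box F=0,\qquad \Box\theta=0,\qquad
\Box|H|\leq|A|^2|H|\quad\mbox{where }H\neq0 .
\end{equation}
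Let $\Phi_{X_0,t_0}=(4\pi(t_0-t))^{-1}e^{-|F-X_0|^2/4(t_0-t)}$. For
compactly supported $f$, Huisken's formula reads
\begin{equation}\label{mono}
\frac d{dt}\int f\Phi_{X_0,t_0}\,d\mu=\int\Big(\Box f-
f\Big|H+\frac{(F-X_0)^\perp}{2(t_0-t)}\Big|^2\Big)\Phi_{X_0,t_0}\,d\mu .
\end{equation}
By White's theorem \cite{Wh}, the curvature is bounded near a point
of Gaussian density one, and smooth proper flows which converge as
measures to a smooth flow of multiplicity one converge smoothly.

\medskip

Fix $m\geq2$ and set
$$\nu=1+\tfrac1m,\qquad \zeta=e^{\pi i/(m+1)},\qquad
G(x,y)=(\zeta^mx,\zeta y).$$
A {\it model curve} is an immersion $F(z)=(az^m,bz)$ of
$\C\setminus\{0\}$, where $(a,b)\neq(0,0)$. It is flat if $ab=0$, and
otherwise it is similar to $(z^m,z)$. Using $zF'=(mx,y)$ one checks
that, for some $\Lambda=\Lambda(m)$, all model curves satisfy
\begin{equation}\label{model}
|F||A|\leq\Lambda,\qquad |\nabla|F||\geq\frac1m,\qquad
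{\rm length}\{|F|=\rho\}\leq2\pi m\rho .
\end{equation}

Let $R\geq10$ be a constant depending only on $m$, to be fixed in
Section 4. A {\it base curve} is a holomorphic embedding
$\iota=(x_0,y_0):\Sigma\to\C^2/\Pi$ with an automorphism $\sigma$
of $\Sigma$ such that $\iota\circ\sigma=G\circ\iota$, of one of the
following two kinds.
\begin{itemize}
\item[(I)] $\Sigma=\C$, $\Pi=0$, $\iota(w)=(w^m,w)$ and
$\sigma w=\zeta w$. We put $p_1=0$ and $Z=\{p_1\}$.
\item[(II)] $\Sigma$ is closed and $\Pi$ is a $G$-invariant lattice.
The points of $Z=\{dx_0=0\}$ are the centers of disjoint coordinate
discs $\{|w|^m\leq R\}$ in which $\sigma w=\zeta w$, and in which the
lift of $\iota$, translated to vanish at the center, satisfies
$$x_0=w^m,\qquad |y_0'(0)|=1,\qquad |y_0|\leq2|w| .$$
At one point $p_1\in Z$ we have $y_0'(0)=1$.
\end{itemize}
Write $r=|w|^m$ and $\phi=\arg w$; in case (II) put $r=R$ outside the
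discs. The flat metric $g_0=|dx_0|^2$ on $\Sigma\setminus Z$ equals
$dr^2+m^2r^2d\phi^2$ in these coordinates.

We now twist the base curve near $p_1$. Let $1<r_1\leq2$, and let
$\beta(r)$ be a smooth real function with $\beta=1$ for $r\leq1$ and
$\beta=0$ for $r\geq r_1$. For $s\in[0,1]$ and $t\geq0$ set
\begin{equation}\label{e}
k_s(r)=e^{2\pi is\beta(r)},\qquad
e(s,t)=\frac1{\Gamma(\nu+1)}\int_0^\infty
k_s(2\sqrt{t\xi})\,\xi^\nu e^{-\xi}\,d\xi .
\end{equation}
Since $k_1=1$ outside $[1,r_1]$, we have $|e(1,t)-1|\leq C(m)\log r_1$.
Also $e(s,t)\to1$ as $t\to\infty$, uniformly in $s$. So we can fix
$r_1$, $\beta$ and then $t_*>0$ such that, for all $s$ and $t$,
\begin{equation}\label{sides}
\begin{gathered}
e(s,0)=e^{2\pi is},\qquad e(0,t)=1,\\
|e(1,t)-1|\leq\tfrac14,\qquad |e(s,t_*)-1|\leq\tfrac14 .
\end{gathered}
\end{equation}
In the disc about $p_1$ let $v_s=\nu^{-1}\re((k_s-1)w^{m+1})$ and
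\begin{equation}\label{V}
V_s=2\partial_{x_0}v_s=\Big(k_s-1+\frac{rk_s'}{2\nu}\Big)w
+\frac{r\bar k_s'}{2\nu}\,\frac{\bar w^{m+1}}{w^m},
\end{equation}
and extend both by zero. For small $\delta>0$ our initial surfaces are
$$F_0=\big(x_0,\delta(y_0+V_s)\big):\Sigma\to
X_\delta=\C^2/{\rm diag}(1,\delta)\Pi .$$
They are immersions, since $dx_0\neq0$ off $Z$, while near $Z$ the
second component is holomorphic with nonzero derivative. They are
Lagrangian because $\re(V_s\,dx_0)=dv_s$, and
$F_0\circ\sigma=G\circ F_0$. They are holomorphic outside the annulus
$1\leq r\leq2$ about $p_1$, where they are graphs with derivatives of
order $\delta$. Thus
\begin{equation}\label{init}
|\theta|+|H|\leq\eta:=C_0\delta\qquad\mbox{at }t=0 .
\end{equation}
By Cauchy's estimates for $y_0$, the constant $C_0$ depends neither
on the base curve nor on $R$. We always assume $\eta\leq1$.

Let $F$ be the flow of $F_0$, with maximal time $T=T(s,\delta)$. By
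(\ref{evol}), (\ref{form}) and $\zeta^{m+1}=-1$,
\begin{equation}\label{odd}
|\theta|\leq\eta,\qquad \theta\circ\sigma=-\theta .
\end{equation}
The letter $D$ denotes the disc $\{r\leq1\}$ about any point of $Z$.
As $G$ fixes no nonzero vector, the center does not move, and we lift
the flow on the coordinate disc to $F=(x,y)$ with $F(0,t)=0$. Since
$\zeta^m\neq\zeta^{\pm1}$, the symmetry forces $dx=0$ at the center.

\section{Properties of the symmetric flows}

In this section all times lie in $[0,t_*]\cap[0,T)$. Constants are
independent of $s$, $t$ and $\delta$, and statements about small
$\delta$ are uniform in $s$ and $t$.

Fix a smooth function $\varphi$ with $0\leq\varphi'\leq1$,
$\varphi(\tau)=\tau$ for $\tau\leq1/4$, and $\varphi$ constant for
$\tau\geq1/3$. Put $\varrho=\varphi(|F|)$ on the discs $D$ and
$\varrho=\varphi(1/3)$ elsewhere. We call the flow {\it controlled} at
time $t$ if, for each disc $D$,
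\begin{itemize}
\item[(a)] $|F|\geq1/2$ on $\partial D$;
\item[(b)] $\varrho|A|\leq\Lambda+1$ on $\Sigma$;
\item[(c)] $F\neq0$ and $|\nabla|F||\geq1/(2m)$ on $D\setminus\{0\}$;
\item[(d)] $c_\rho=D\cap\{|F|=\rho\}$ has length at most
$2\pi(m+1)\rho$ for $0<\rho\leq1/4$.
\end{itemize}
By (a) and (c), the gradient lines of $|F|$ identify all the sets
$c_\rho$ with one another. So each $c_\rho$ is a $\sigma$-invariant
embedded circle around the center. The coarea formula gives
\begin{equation}\label{area}
{\rm area}\,(D\cap\{|F|\leq\rho\})\leq C\rho^2,\qquad \rho\leq1/4 .
\end{equation}

\begin{lemma}\label{l0}
For small $\delta$ the flow is controlled at time zero, and
$\varrho^{k+1}|\nabla^kA|\leq C(k)$ at that time.
\end{lemma}

\pf For fixed $r_0>0$, the derivatives of $F_0$ on $\{r\geq r_0\}$
differ by $O(\delta)$ from those of the flat immersion $(x_0,0)$. If
$w_j\to0$ in $D\setminus\{0\}$, then for arbitrary $s_j$ and
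$\delta_j$ the holomorphic maps $z\mapsto F_0(w_jz)/|F_0(w_j)|$
subconverge to a model curve. The quantities in question are scale
invariant near the center. So the derivative bounds, (b), (c), and
then (d) follow from (\ref{model}) by contradiction. Condition (a) is
clear. \QED

The next estimate is a weighted parabolic form of the argument
of \cite{HL}.

\begin{proposition}\label{speed}
If the flow is controlled on $[0,t']$, then $\varrho|H|\leq C_1\delta$
on $\Sigma\times[0,t']$, where $C_1$ depends only on $m$ and $C_0$.
\end{proposition}

\pf Let $c=\cos(\theta/\eta)\geq\cos1$, and consider
$$f=\frac{\varrho|H|}{\cos(\theta/\eta)} .$$
By (\ref{evol}) we have
$$\Box c=c\,\frac{|H|^2}{\eta^2},\qquad
|\nabla\log c|\leq\frac{2|H|}\eta,\qquad
|\nabla\varrho|\leq1,\qquad \varrho|\Box\varrho|\leq C .$$
Therefore, where $f>0$,
$$\Box\log f\leq|A|^2-\frac{|H|^2}{\eta^2}+|\nabla\log|H||^2
-|\nabla\log c|^2+\frac C{\varrho^2}.$$
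Suppose that $\sup f$ exceeds its value at time zero and is attained.
At that point $\Box\log f\geq0$ and
$\nabla\log|H|=\nabla\log c-\nabla\log\varrho$. Multiplying by
$\varrho^2$, we find that $q=\varrho|H|/\eta$ satisfies
$$q^2\leq(\Lambda+1)^2+4q+C .$$
If the supremum is not attained, the generalized maximum principle
applies, because $f$ and $|A|$ are bounded on $\Sigma\times[0,t']$. It
gives the same inequality up to $o(1)$ along a maximizing sequence.
Together with (\ref{init}) this proves $f\leq C\eta$. \QED

Set $B=2+\sup_{s}\sup|V_s|+4C_1t_*$. This constant too is independent
of the base curve and of $R$.

\begin{lemma}\label{close}
If the flow is controlled on $[0,t']$, then on this interval:
\begin{enumerate}
\item $\varrho^{k+1}|\nabla^kA|\leq C(k)$ for all $k$;
\item $|\varrho^2(p,t)-\varrho^2(p,0)|\leq C\delta$;
\item for fixed $r_0>0$ and $k$, the $C^k(g_0)$ norm of
$F(\cdot,t)-F_0$ on $\{r\geq r_0\}$ tends to zero as $\delta\to0$;
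\item $|x-x_0|\leq B\delta$ and $|y/\delta-y_0|\leq B-2$ on
$\{r\geq1\}$, while $|x|\leq1+B\delta$ and $|y|\leq B\delta$ on $D$.
\end{enumerate}
\end{lemma}

\pf By (b), $|\partial_t\varrho^2|\leq2\varrho|H|\leq C$, and
$|\nabla\varrho|\leq1$. Hence $\varrho$ is comparable to
$\varrho(p,t)$ on a backward parabolic neighborhood of $(p,t)$ whose
size is a fixed multiple of $\varrho(p,t)$. The interior estimates and
Lemma \ref{l0} give (1). Proposition \ref{speed} gives
$|\partial_t\varrho^2|\leq2C_1\delta$, and so (2).

By (2), $\varrho$ is bounded below on $\{r\geq r_0\}$ for small
$\delta$. Interpolating between Proposition \ref{speed} and (1), we see
that $H$ and $\partial_tg=-2\langle H,A\rangle$ tend to zero there with
all derivatives. Integration in time gives (3). On $\{r\geq1\}$ we
have $|H|\leq4C_1\delta$, which gives the first half of (4). The second
half follows from the maximum principle for $x$ and $y$ on $D$. \QED

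By (2), points at which $\varrho$ is bounded below stay away from $Z$
as $\delta\to0$, so (3) applies to them. The small scales are described
by the following lemma.

\begin{lemma}\label{compact}
Let $F_j:D\to\C^2$ be time slices of flows which are controlled up to
those times, and let $\rho_j\to0$. Suppose that $\theta_j\to0$
uniformly on $\{K^{-1}\rho_j\leq|F_j|\leq K\rho_j\}$ for every $K$.
Then, after reparametrization, a subsequence of $\rho_j^{-1}F_j$
converges smoothly on these annuli to a model curve.
\end{lemma}

\pf Rescale by $\rho_j^{-1}$. Parametrize the positively oriented
circle $\{|F|=1\}$ by $\R/{\mathbf Z}$ with constant speed. The speed
is bounded above by (d), and below because $|GF-F|\geq c(m)|F|$. Extend
the parametrization by the flow of $\nabla|F|/|\nabla|F||^2$. In these
coordinates $\sigma$ is the translation by $1/(2m+2)$. By (c) and Lemma
\ref{close}(1), a subsequence converges smoothly on compact sets to an
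equivariant immersion $F$ of $(0,\infty)\times\R/{\mathbf Z}$, with
$|F|$ equal to the first coordinate. The limit has $\theta=0$, so it
is holomorphic. It satisfies (d) and (\ref{area}) for all $\rho>0$.

On each annulus $\{\rho\leq|F|\leq2\rho\}$ we have
$\int|\nabla\log|F||^2\leq C$, so its conformal modulus is bounded
below. The limit is therefore conformal to $\C\setminus\{0\}$, with a
coordinate $z$ such that $F\to0$ as $z\to0$, and $F$ extends to an
entire map. The automorphism $\sigma$ has finite order and preserves
both ends, so it is a rotation. Its rotation number shows that
$\sigma z=\zeta z$.

By (d), the flux of the subharmonic function $\log|F|$ through each
level circle is at most $2\pi(m+1)$. By Jensen's formula its mean over
$\{|z|=\ell\}$ is at most $(m+1)\log\ell+C$ for large $\ell$. It is
positive for large $|z|$, so Poisson's inequality gives
$\log|F|\leq C\log|z|$ there. Thus $F$ is a polynomial map, and its
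degree is at most $m+1$. Finally, $F(\zeta z)=GF(z)$ allows only
exponents congruent to $m$ in $x$, and to $1$ in $y$, modulo $2m+2$.
Hence $F=(az^m,bz)$. \QED

\begin{proposition}\label{control}
For small $\delta$, the flow is controlled on $[0,t_*]\cap[0,T)$.
\end{proposition}

\pf We claim that, for small $\delta$, control on $[0,t']$ implies
(a)--(d) at time $t'$ with the better constants
$$\tfrac34,\qquad \Lambda+\tfrac12,\qquad \tfrac2{3m},\qquad
2\pi(m+\tfrac12).$$
For (a) this follows from Lemma \ref{close}(4). Suppose that one of the
others fails along a sequence $\delta_j\to0$, at a point or on a level
circle where $\varrho=\rho_j$. If $\rho_j$ is bounded below, the
immersions are close to $(x_0,0)$ there by Lemma \ref{close}(2),(3),
which is a contradiction. If $\rho_j\to0$ along a subsequence, then
Lemma \ref{compact} applies by (\ref{odd}), and we contradict
(\ref{model}). This proves the claim.

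On a compact subinterval of $[0,T)$ the flow has bounded geometry. In
particular $|\nabla|F||\to1$ and ${\rm length}(c_\rho)/\rho\to2\pi$
at the center, uniformly for times near $t'$. So the improved
inequalities at $t'$ imply control for a little longer.

Control is also a closed condition in time. Only the condition
$F\neq0$ needs comment. If $F(p,t')=0$ with $p\neq0$, then $|F|^2$ has
a nondegenerate interior minimum at $p$. It then has a critical point
near $p$ at slightly earlier times, which (c) forbids. With Lemma
\ref{l0} the proposition follows. \QED

We can now define the period. Call
$\gamma=\{p\in D\setminus\{0\}:|x|=|y|\}$ the {\it waist} of $D$.

\begin{proposition}\label{period}
For small $\delta$ the waist is an embedded circle around the center,
cut out transversally, with $|x|<|y|$ inside it (off the center) and
$|x|>|y|$ outside. On the closed annulus between $\gamma$ and
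$\partial D$, the function $x$ has a unique continuous $m$-th root $W$
which is close to $w$ on $\partial D$. The period
$$E=\frac1{2\pi i}\int_\gamma\frac{y\,dW}{W^2}$$
is not zero. For fixed $\rho\in(0,1/8]$ and $\delta$ small depending
on $\rho$,
\begin{equation}\label{stokes}
\Big|E-\frac1{2\pi i}\int_{\{r=\rho\}}\frac{y\,dW}{W^2}\Big|
\leq C\delta\rho^{1-1/m},
\end{equation}
where $C$ is independent of $\rho$.
\end{proposition}

\pf Consider $\delta_j\to0$ and points $p_j$ of the waists. By Lemma
\ref{close}(4), $\rho_j=|F(p_j)|\to0$. The model curve given by Lemma
\ref{compact} contains a point with $|x|=|y|$, so $ab\neq0$. On it
$|x|/|y|=|a/b||z|^{m-1}$ has positive derivative along $\nabla|F|$.
Hence for small $\delta$ this derivative is positive at every point of
$\gamma$. Now $|x|/|y|\to0$ at the center, and $|x|>|y|$ where
$|F|\geq1/4$. So each gradient line from the center to $c_{1/4}$ meets
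$\gamma$ exactly once, which proves the first statement. Outside
$\gamma$ the function $x$ does not vanish, and it has winding number
$m$ on $\partial D$. This gives $W$.

Along the sequence above, the rescaled waists converge smoothly to the
circle $\{|x|=|y|\}$ of the model. On it a subsequence of the rescaled
roots converges to $a^{1/m}z$, for some choice of $a^{1/m}$. Therefore
$\rho_j^{1/m-1}|E_j|\to|b||a|^{-1/m}\neq0$, and so $E\neq0$ for small
$\delta$.

Let $U$ be the annulus between $\gamma$ and $\{r=\rho\}$. Since
$dW/W=dx/(mx)$, Stokes' formula and (\ref{form}) express the
difference of the two periods as a weighted area:
$$\frac1{2\pi i}\int_{\{r=\rho\}}\frac{y\,dW}{W^2}-E
=\frac1{2\pi m}\int_U\frac{\sin\theta}{xW}\,d\mu .$$
On $U$ we have $|x|\geq|F|/\sqrt2$, and $|F|\leq2\rho$ by Lemma
\ref{close}(2). By (c), (d) and the coarea formula, the right side is
at most $C\delta\int_0^{2\rho}\tau^{-1/m}d\tau$ in absolute value. \QED

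\section{Proof of the main theorem in $\C^2$}

We first introduce the linear problem. Let $h_s(r,t)$ be the bounded
solution of
$$\partial_th=h_{rr}+\frac{2\nu-1}r\,h_r,\qquad
h_s(r,0)=k_s+\frac{rk_s'}{2\nu}
=\frac{(r^{2\nu}k_s)'}{2\nu r^{2\nu-1}},$$
given by the Bessel heat kernel of dimension $2\nu$ (\cite{RY}, Chapter
XI). It is continuous on $[0,\infty)^2$, and it tends to $1$ as
$r\to\infty$, uniformly for $s\in[0,1]$ and $t\leq t_*$. The formula
for the kernel at $r=0$ and an integration by parts give
\begin{equation}\label{center}
h_s(0,t)=\frac2{\Gamma(\nu)(4t)^\nu}\int_0^\infty
h_s(r,0)\,r^{2\nu-1}e^{-r^2/4t}\,dr=e(s,t).
\end{equation}
We now fix $R\geq10B$ so large that
\begin{equation}\label{R}
BR^{-1/m}+|h_s(R,t)-1|\leq\tfrac18\qquad
\mbox{for } s\in[0,1],\ t\in[0,t_*].
\end{equation}
The next two propositions hold for base curves of both kinds.

\begin{proposition}\label{blow}
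For every sufficiently small $\delta$ there is $s\in[0,1]$ such that
$T(s,\delta)\leq t_*$.
\end{proposition}

\pf Suppose instead that $\delta_j\to0$ and $T(s,\delta_j)>t_*$ for all
$s$. By Proposition \ref{period} and continuous dependence, the period
of the disc about $p_1$ is a continuous function $E_j(s,t)$ without
zeros on the rectangle $Q=[0,1]\times[0,t_*]$. We shall show that, for
large $j$,
\begin{equation}\label{approx}
|\delta_j^{-1}E_j-e|\leq\tfrac14\qquad\mbox{on }Q .
\end{equation}
By (\ref{sides}), $|e|\geq3/4$ on $\partial Q$, and $e$ has winding
number one along $\partial Q$. By (\ref{approx}) so has $E_j$. This is
impossible for a function without zeros in $Q$.

If (\ref{approx}) is false, then after passing to a subsequence it
fails at points $(s_j,t_j)\to(s,\bar t)$. Consider the flows with
parameters $(s_j,\delta_j)$ on the disc $\{r\leq R\}$ about $p_1$. The
functions $Y_j=y/\delta_j$ solve the heat equations of the induced
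metrics. By Lemma \ref{close} they are uniformly bounded, and the
metrics converge smoothly to $g_0$ away from the center. The initial
values converge smoothly to $y_0+V_s$. By linear parabolic estimates, a
subsequence converges locally uniformly on
$\{0<r\leq R\}\times[0,t_*]$ to a bounded solution $Y$ of the heat
equation of $g_0$. Its Fourier coefficient
$\psi=\frac1{2\pi}\int_0^{2\pi}Ye^{-i\phi}d\phi$ satisfies
\begin{equation}\label{mode}
\partial_t\psi=\psi_{rr}+\frac{\psi_r}r-\frac{\psi}{m^2r^2}.
\end{equation}
By (\ref{V}) and $y_0'(0)=1$ we have $\psi(r,0)=r^{1/m}h_s(r,0)$, and
by Lemma \ref{close}(4) we have $|\psi(R,t)-R^{1/m}|\leq B$.

The functions $r^{1/m}h_s$ and $r^{\pm1/m}$ also solve (\ref{mode}).
The bounded solution $\psi-r^{1/m}h_s$ vanishes at $t=0$, and by
(\ref{R}) its modulus is at most $R^{1/m}/8$ at $r=R$. Comparing it
with $r^{1/m}/8+\epsilon r^{-1/m}$ and letting $\epsilon\to0$, we get
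$$|r^{-1/m}\psi(r,t)-h_s(r,t)|\leq\tfrac18 .$$
For fixed small $\rho$ we have $W\to w$ smoothly on $\{r=\rho\}$. So,
at the times $t_j$,
$$\frac1{2\pi i\delta_j}\int_{\{r=\rho\}}\frac{y\,dW}{W^2}
\longrightarrow\frac1{2\pi i}\int_{\{r=\rho\}}\frac{Y\,dw}{w^2}
=\rho^{-1/m}\psi(\rho,\bar t).$$
With (\ref{stokes}) this gives
$$\limsup_{j\to\infty}|\delta_j^{-1}E_j(s_j,t_j)-h_s(\rho,\bar t)|
\leq\tfrac18+C\rho^{1-1/m}.$$
Let $\rho\to0$. By (\ref{center}) and the continuity of $e$, we
contradict the choice of $(s_j,t_j)$. \QED

\begin{proposition}\label{tangent}
Let $\delta$ be small and $T=T(s,\delta)\leq t_*$. Then $|A|$ stays
bounded outside the discs $D$. If $|A|$ is unbounded on $D$, then the
origin is the only singular point of $F|_D$. It is an $m$-fold planar
singularity of $F|_D$ with plane $\{y=0\}$, and $F|_D$ has property
{\rm(2)} of Main Theorem 1.
\end{proposition}

\pf The location of the singular points follows from (b). From now on
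$\delta$ is fixed and integrals are taken over $D$. Let $\chi$ be a
cutoff function of $|F|$, equal to $1$ for $|F|\leq1/8$ and to $0$ for
$|F|\geq1/4$.

{\it The tangent flow.} As in \cite{CL} and \cite{HL}, we use
(\ref{mono}) with the weight $1/\cos\theta$, which satisfies
$\Box(1/\cos\theta)\leq-|H|^2/\cos\theta$. Take $f=\chi/\cos\theta$.
The terms containing derivatives of $\chi$ are bounded, so
$$\int_0^T\!\!\int\chi\Big(|H|^2+\Big|H+\frac{F^\perp}{2(T-t)}\Big|^2
\Big)\Phi_{0,T}\,d\mu\,dt<\infty .$$
Let $\ell_j\to0$, and consider the rescaled flows
$\ell_j^{-1}F(\cdot,T+\ell_j^2\tau)$ for $\tau<0$. The last inequality
and Lemma \ref{close}(1) show that on them $H\to0$ and $F^\perp\to0$,
locally uniformly in $(\C^2\setminus\{0\})\times(-\infty,0)$. By
(\ref{odd}), $\theta$ has a zero on each level circle. As
$|\nabla\theta|=|H|$, condition (d) shows that $\theta\to0$ in the same
sense.

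By Lemma \ref{compact}, each time slice subconverges to a model curve
with $F^\perp=0$, that is, with $ab=0$. By (\ref{area}) no area
concentrates at the origin. So the limit measure is either the plane
$\{x=0\}$ with multiplicity one, or the plane $\{y=0\}$ with
multiplicity $m$. In the first case the Gaussian density at $(0,T)$ is
one, and White's theorem bounds the curvature, contrary to our
assumption. Hence the second case holds for every sequence and every
$\tau<0$.

{\it The curvature scale.} Suppose that $t_j\to T$ and
$X_j=F(p_j,t_j)\to0$. Apply (\ref{mono}) to $f=\chi\theta^2$ with
center $(X_j,t_j)$, starting from the time $T-\ell^2$. Since
$\Box\theta^2\leq0$, we obtain
$$\limsup_{j\to\infty}\theta^2(p_j,t_j)\leq
\int\chi\theta^2\Phi_{0,T}\,d\mu\Big|_{t=T-\ell^2}+C\ell^2 .$$
By the first part of the proof and (\ref{area}), the right side tends
to zero with $\ell$. Thus $\theta\to0$ as $(F,t)\to(0,T)$.

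Let $\lambda(t)$ be the maximum of $|x|$ on the waist. For each
$\epsilon>0$ and $t$ near $T$, the first part gives $|x|>|y|$ on the
circle $\{|F|=\epsilon\sqrt{T-t}\}$. So the waist lies inside this
circle, and $\lambda(t)=o(\sqrt{T-t})$. Given $t_j\to T$, put
$\lambda_j=\lambda(t_j)$ and consider the flows
$\lambda_j^{-1}F(\cdot,t_j+\lambda_j^2\tau)$ for bounded $\tau$. By
Lemma \ref{compact}, the slices $\tau=0$ subconverge away from the
origin to a model curve containing a point with $|x|=|y|=1$. Its
closure is $\{x=\kappa y^m\}$ with $|\kappa|=1$. Since $\theta\to0$,
interpolation shows that $H$ and its derivatives tend to zero away
from the origin. So all slices have this same limit. By (\ref{area})
they converge to it as measures. The limit is smooth and has
multiplicity one, so by White's theorem the convergence is smooth
across the origin as well. The limit is not flat. Together with (b),
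this shows that $\lambda(t)\sup_D|A|$ is bounded above and below by
positive constants as $t\to T$. \QED

{\it Proof of Main Theorem 1.} Take the base curve (I). We check that
$F_0$ is an embedding for every $s$. It is proper, and its second
component is $2\delta\partial_{x_0}u_s$, where
$u_s=\nu^{-1}\re(k_sw^{m+1})$. Two distinct points with the same
$x_0$ have the form $w\neq0$ and $\xi w$, with $\xi^m=1$ and
$\xi\neq1$. They have the same image only if $w$ is a critical point of
$$u_s(w)-u_s(\xi w)=\frac{|1-\xi|}\nu\,r^\nu
\cos\big((m+1)\phi+2\pi s\beta(r)+\arg(1-\xi)\big).$$
Where the $\phi$-derivative of this function vanishes, its
$r$-derivative equals $\pm|1-\xi|r^{\nu-1}\neq0$. So $F_0$ is injective.

As $s$ varies, these Lagrangian embeddings change only in a fixed disc.
The isotopy is therefore exact, and it is induced by a compactly
supported Hamiltonian isotopy. It starts at the special Lagrangian
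$(w^m,\delta w)$. Choose $\delta$ small, with $C_0\delta<\varepsilon$
and $B\delta\leq1/2$, and choose $s$ by Proposition \ref{blow}. By
Lemma \ref{close}(4), $|F|\geq1/2$ outside $D$ at all times. Hence (1)
and (2) follow from Proposition \ref{tangent}. \QED

\section{A compact blow-up example}

In this section $m=2$ and $\zeta=e^{\pi i/3}$. It remains to find a
base curve of kind (II), and to check that other parts of the surface
stay away from the singular point.

Let $\Sigma$ be the closed Riemann surface of genus two defined by
$v^2=z^6+1$, with $\sigma(z,v)=(\zeta z,v)$. Let $p_1=(0,1)$ and
$p_2=(0,-1)$. For $N\geq1$ consider the Abel-Jacobi embedding
$$\iota=(x_0,y_0)=\Big(N^2\int_{p_1}\frac{2z\,dz}v,\
N\int_{p_1}\frac{dz}v\Big):\Sigma\to\C^2/\Pi ,$$
where $\Pi$ is the period lattice. Then $G\Pi=\Pi$,
$\iota\circ\sigma=G\circ\iota$, and $Z=\{p_1,p_2\}$. Near $p_1$ the
coordinate $w=\sqrt{x_0}=Nz(1+O(z^6))$ satisfies $\sigma w=\zeta w$, and
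$$x_0=w^2,\qquad y_0=w\big(1+O(w^6/N^6)\big).$$
Near $p_2$ the same holds with $w=iNz(1+O(z^6))$ and an extra factor
$i$ in $y_0$. So $\iota$ is a base curve for large $N$.

\medskip

{\it Proof of Main Theorem 2.} The torus and the curve are obtained
from those with $N=1$ by the map ${\rm diag}(N^2,N)$. So for large $N$
the balls of radius $R$ about $\iota(p_1)$ and $\iota(p_2)$ are
embedded and disjoint, and each meets $\iota(\Sigma)$ only in the
local branch $(w^2,y_0(w))$.

As $N\to\infty$, the maps $(x_0,y_0+V_s)$ on the disc $\{r\leq R\}$
about $p_1$ converge smoothly, uniformly in $s$, to the embeddings of
Section 4 with $\delta=1$. So they are embeddings of this disc for
large $N$. They differ from $\iota$ only on $\{r\leq2\}$, whose image
lies in the first ball. Fix such an $N$. Then $(x_0,y_0+V_s)$ embeds
$\Sigma$ in $\C^2/\Pi$, and hence $F_0$ embeds $\Sigma$ in $X_\delta$
for all $s$ and $\delta$. The isotopy in $s$ is supported in a disc, so
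it is Hamiltonian, and it starts at a special Lagrangian.

Choose $\delta$ small, with $C_0\delta<\varepsilon$ and
$B\delta\leq1/2$, and choose $s$ by Proposition \ref{blow}. Let $D$ be
the disc about $p_k$. By Proposition \ref{tangent}, it suffices to show
that $F(\Sigma\setminus D,t)$ avoids a fixed neighborhood of
$F_0(p_k)$. Consider $\tilde F=(x,y/\delta):\Sigma\to\C^2/\Pi$. By
Lemma \ref{close}(4), $\tilde F$ maps the other disc into the other
ball. Suppose that $r(q)\geq1$ and that $\tilde F(q,t)$ is within
distance $1/4$ of $\iota(p_k)$. By the same lemma, $\iota(q)$ is within
distance $2B<R$ of $\iota(p_k)$, so $q$ lies on the local branch at
$p_k$. But there $|x(q,t)|\geq r(q)-B\delta\geq1/2$, a contradiction.
\QED

\end{document}
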